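\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cz}{\mathcal{Z}}
\newcommand{\angb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Finite Dependence and Quantum Locality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A locally checkable labelling problem is constructed which has a 1-dependent
solution on every graph within its degree bound, but which requires
$\Omega(n^{1/4})$ rounds of quantum communication, even with arbitrary prior
entanglement. Further problems are obtained with polylogarithmic dependence
range and, without prior entanglement, quantum complexity
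$\Omega(n^{1/2-\epsilon})$. Here the exponent $1/2$ is best possible. The main
construction rests on a cubic functional, defined by cup products in
characteristic 3, which is additive on cocycles.
\end{abstract}

\maketitle

\section{Introduction}

A locally checkable labelling problem, or LCL, asks for a labelling of a graph
of bounded degree in which every ball of some fixed radius belongs to a given
finite list. See Naor and Stockmeyer \cite{ns}. In the quantum-LOCAL model the
$n$ nodes of the graph are quantum computers, and the complexity of a problem is
the number of rounds in which neighbours must exchange messages. The output of a
$T$-round algorithm has two properties which make no mention of quantum
mechanics. It is \emph{non-signalling}, in that the outputs on a set of nodes
are not influenced by inputs at distance greater than $T$, and it has
\emph{bounded dependence}, in that outputs at distance greater than $2T$ are
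independent. The first property persists if the nodes share an entangled state
in advance. See \cite{gkm}, \cite{af} and \cite{akb}. Lower bounds for quantum
algorithms are usually derived from these two properties alone, and it is
natural to ask how much is lost in doing so.

The finitely dependent colourings of Holroyd and Liggett \cite{hl} provided the
first test. Coiteux-Roy et al.\ \cite{coi} showed that anonymous quantum
algorithms cannot quickly 3-colour cycles with probability exactly one. In the
standard model, where a small error is allowed, Gur and Li \cite{gl} showed that
one round of one-way communication does not suffice for four colours. However
Flin, Li and Suomela \cite{fls} have shown that a constant number of rounds is
enough for three colours, so that these problems separate the models by a
constant only. Gur and Li \cite[Open Problem 2]{gl} ask whether quantum locality
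can be asymptotically larger than bounded-dependence locality, and how large the
gap can be.

The substance of the question lies with LCLs. (Without local checkability one
may ask the nodes of a path for bits whose sum is the product of two input bits
held at the ends. The uniform solution is 1-dependent, while a fast quantum
algorithm would be playing the CHSH game.) We answer it for LCLs, with no
promise on the input, by constructing
\medskip

(a) an LCL with a 1-dependent non-signalling solution, making no use of
identifiers or of $n$, for which quantum algorithms need $\Omega(n^{1/4})$
rounds, even with prior entanglement and a small constant error
(Theorem~\ref{main}),
\medskip

(b) for each $k$, an LCL of bounded-dependence locality $O(\log^k n)$ for which
quantum algorithms without prior entanglement need $\Omega(n^{k/(2k+1)})$ rounds
(Theorem~\ref{second}).
\medskip

\noindent
Thus (a) separates the bounded-dependence model from quantum-LOCAL, and also the
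non-signalling model from quantum-LOCAL with a shared state, with constant
locality on one side and polynomial locality on the other. Balliu et al.\
\cite{bal-adv} have shown that an LCL of bounded-dependence locality $T$ has a
classical randomised algorithm with $\tilde O(\sqrt{nT})$ rounds, and so the
limiting exponent $1/2$ in (b) cannot be increased.

The problem in (a) is linear. The input determines a space $\cz$ of cocycles and
a function $Q:\cz\to\F_3$, and the nodes must output a linear functional which
agrees with $Q$ on the coboundaries of single nodes. The function $Q$ is a sum
of local cubic terms. Nevertheless it is additive, and the uniform distribution
on its linear extensions is then 1-dependent. On a four-dimensional box any fast
algorithm is forced to reproduce $Q$ on certain large cocycles as well, and in
doing so it wins the magic square game modulo 3.

Several of the ingredients have precedents. Nonlocal games were played across a
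network in \cite{bar}, \cite{lnr} and \cite{bgkt} in order to bound classical
computation. That the magic square has no operator solution for odd moduli is
due to Qassim and Wallman \cite{qw}, and we give a quantitative form by a planar
cancellation argument of the kind used by Arkhipov \cite{ark}. The evaluation of
group cochains on a flat connection follows Dijkgraaf and Witten \cite{dw}, and
cohomology was applied to magic squares in \cite{orbr}.

In Section 2 we fix the models. Section 3 contains the algebra, and in Section 4
we define the problem and obtain its finitely dependent solution. The quantum
lower bound is proved in Section 5. Section 6, which is independent of Sections
3 to 5, is concerned with (b).

\section{Problems and Outcomes}

An LCL is specified by a degree bound, finite input and output alphabets for
nodes and half-edges, and a finite list of permitted labelled balls of a fixed
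radius. An \emph{instance} is any finite graph within the degree bound with any
input labelling. An output is \emph{valid} if all its balls are permitted.

\begin{defn}[\cite{akb}]\label{bd}
An \emph{outcome} assigns to each instance a probability distribution on
outputs. It has \emph{bounded-dependence locality} $T=T(n)$ if, for instances
with $n$ nodes,

(i) the distribution of the outputs on any set $S$ of nodes is determined by the
labelled radius $T$ neighbourhood of $S$,

(ii) the outputs on two sets with disjoint radius $T$ neighbourhoods are
independent.

\noindent
It is \emph{1-dependent} if the outputs on any two sets at distance at least 2
are independent.
\end{defn}

All the outcomes constructed below are supported on valid outputs.

In a $T$-round quantum-LOCAL algorithm each node knows $n$, its own input and a
unique identifier. There are $T+1$ layers of local operations, numbered
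$0,\dots,T$, and between consecutive layers adjacent nodes exchange quantum
registers of any size. The last layer is a measurement giving the output. By
adding ancillas we may suppose that the other layers are unitary and that the
measurements are projective. An algorithm \emph{with prior entanglement} starts
from an arbitrary joint state, which we allow to depend on the graph and the
identifiers, but not on the input labels.

We use the following consequences of the light cone structure \cite{gkm},
\cite{akb}. In both models, changing input labels at distance greater than $T$
from $S$ does not change the distribution of the outputs on $S$. Without prior
entanglement (i) and (ii) hold in full, identifiers and port numbers being
counted as labels.

\section{Cubic Cochains}

Let $\F=\F_3$. A \emph{$j$-cochain} on a finite-dimensional $\F$-space $E$ will
mean a formal polynomial $c(w_1,\dots,w_j)$ in the coordinates of $j$ vectors of
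$E$. The coboundary is that of group cohomology,
\begin{multline*}
dc(w_1,\dots,w_{j+1})=c(w_2,\dots,w_{j+1})
+\sum_{i=1}^j(-1)^ic(\dots,w_i+w_{i+1},\dots)\\
+(-1)^{j+1}c(w_1,\dots,w_j).
\end{multline*}
The cup product $c\cup c'$ is $c$ of the first arguments times $c'$ of the
remaining ones, and it obeys the Leibniz rule.

Write $P^*(E)$ for the complex of homogeneous cubic cochains. Denote the vectors
of $E\oplus E$ by $(w,w')$ and let $M^*(E)\subseteq P^*(E\oplus E)$ be spanned
by the \emph{mixed} monomials, those involving both primed and unprimed
variables. This is a direct summand of the complex $P^*(E\oplus E)$, and
$P^0=M^0=0$. Polarisation,
\[
\delta c(w,w')=c(w+w')-c(w)-c(w'),\qquad w,w'\in E^j,
\]
is a map of complexes $P^*(E)\to M^*(E)$ which commutes with restriction to
subspaces.

\begin{lma}\label{mixed}
The complex $M^*(E)$ has no cohomology in dimensions $j\le2$.
\end{lma}

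\begin{proof}
Choose coordinates in each copy of $E$. By the Eilenberg--Zilber and K\"unneth
theorems the cohomology of all polynomial cochains on $E\oplus E$ is the tensor
product of the cohomologies for the single coordinates, compatibly with the
degree in each coordinate. For one coordinate we compute with normalised
cochains, those divisible by $w_1\cdots w_j$. In degree 0 these are the
constants, with $j=0$, and in degree 1 they are the multiples of $w_1$, with
$j=1$. In degree 2 they are spanned by $w_1^2$ and $w_1w_2$, and there is no
cohomology since $d(w_1^2)=-2w_1w_2\ne0$.

A mixed cubic monomial has degree at most 2 in each coordinate. Thus cohomology
occurs in $M^*(E)$ only where three coordinates have degree 1, and then $j=3$.
\end{proof}

Let $V=\F^3$. For linear maps $f,g,h:E\to V$ define
\[
[f,g,h](w_1,w_2,w_3)=\det(fw_1,gw_2,hw_3).
\]
It is parts (ii) and (iii) of the next lemma which depend on the characteristic.

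\begin{lma}\label{det}
(i) The cochain $[f,g,h]$ is a cocycle, and its cohomology class is a symmetric
trilinear function of $f,g,h$.

(ii) There is $\eta\in P^2(V)$ with $d\eta=\det$.

(iii) The restriction of $\eta$ to any plane in $V$ is a coboundary.
\end{lma}

\begin{proof}
(i) Linear forms are 1-cocycles, and for two of these
$\xi\cup\zeta+\zeta\cup\xi=-d(\xi\zeta)$. Now
$[f,g,h]=\sum_\pi\sgn(\pi)\,f_{\pi1}\cup g_{\pi2}\cup h_{\pi3}$, and on
interchanging two adjacent factors the sign from the cup product cancels the
sign from the determinant.

(ii) Let $\ell$ be the first coordinate and let $\sigma$ be the $2\times2$
determinant in the other two. Put $\eta(v,w)=\ell(w-v)\sigma(v,w)$. With
$\ell_i=\ell(w_i)$ and $\sigma_{ij}=\sigma(w_i,w_j)$ we have
\begin{align*}
d\eta&=(\ell_3-\ell_2)\sigma_{23}
-(\ell_3-\ell_1-\ell_2)(\sigma_{13}+\sigma_{23})\\
&\qquad+(\ell_2+\ell_3-\ell_1)(\sigma_{12}+\sigma_{13})
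-(\ell_2-\ell_1)\sigma_{12}\\
&=\ell_1\sigma_{23}+2\ell_2\sigma_{13}+\ell_3\sigma_{12},
\end{align*}
and this is the determinant since $2=-1$.

(iii) Choose coordinates $s,t$ in the plane so that $\ell$ is a multiple of $s$.
Then $\eta$ is a multiple of
\[
(s_2-s_1)(s_1t_2-t_1s_2)=s_1s_2t_1+s_1s_2t_2-s_1^2t_2-s_2^2t_1=d(s^2t).\qedhere
\]
\end{proof}

We now introduce ten subspaces, which will serve as input labels. Let
\[
o_0=(0,0,0),\quad o_1=(1,0,0),\quad o_2=(1,1,0),\quad o_3=(1,1,1)
\]
be the vertices of a tetrahedron in $V$, and let $V_l$ be the plane spanned by
the differences of the vertices other than $o_l$. In $\F^2$ let
\[
r_0=(1,1),\quad r_1=(0,-1),\quad r_2=(-1,0),
\]
so that $r_0+r_1+r_2=0$. Put $W=\F^2\otimes\F^2\otimes V$ and let $\Lambda$
consist of the subspaces
\[
X_x=r_x\otimes\F^2\otimes V,\qquad Y_y=\F^2\otimes r_y\otimes V,\qquad
Z_l=\F^2\otimes\F^2\otimes V_l,
\]
for $0\le x,y\le2$ and $0\le l\le3$. View an element of $W$ as a matrix
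\[
\begin{bmatrix}g_1&h_1\\ g_2&h_2\end{bmatrix}
\]
over $V$, so that $g_i,h_i$ are linear maps $W\to V$. In $X_0$ the rows are
equal, in $X_1$ the first row vanishes and in $X_2$ the second row vanishes. The
spaces $Y_y$ are described in the same way by columns. We identify $X_0\cap Y_0$
with $V$.

Form the double complexes
\[
K^{i,j}=\prod_{\lambda_0,\dots,\lambda_i\in\Lambda}
P^j(\lambda_0\cap\dots\cap\lambda_i),\qquad
L^{i,j}=\prod_{\lambda_0,\dots,\lambda_i\in\Lambda}
M^j(\lambda_0\cap\dots\cap\lambda_i),
\]
with total differential $D=\check d+(-1)^id$, where $\check d$ is the \v Cech
differential, the alternating sum of restrictions. Polarisation gives a map
$\delta:K\to L$ commuting with $D$. A cocycle in $M^3(W)$ determines, by
restriction, a $D$-cocycle in $L^{0,3}$, which we denote by the same letter.

By Lemma \ref{det} choose $\theta_l\in P^1(V_l)$ with $d\theta_l=\eta|V_l$. Let
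$q\in K^{0,3}\oplus K^{1,2}\oplus K^{2,1}$ be alternating in the labels, with
\begin{equation}\label{q}
q_{X_0}=[g_1,g_1,h_1],\qquad q_{X_0Y_0}=-\eta,\qquad q_{X_0Y_0Z_l}=\theta_l,
\end{equation}
and with zero components on all tuples which are not rearrangements of these.

\begin{prop}\label{polar}
There are a cocycle $\beta\in M^3(W)$ and an element $\gamma$ of $L$, of total
dimension 2, such that $\delta q=\beta+D\gamma$.
\end{prop}

\begin{proof}
We first show that $D\delta q=0$. The element $Dq$ is alternating, and its
$(0,4)$ component vanishes by Lemma \ref{det}(i). The cochain $q_{X_0}$
restricts to $\det$ on $X_0\cap Y_0$ and to zero on $X_0\cap\lambda$ for every
other $\lambda\ne X_0$, so the $(1,3)$ component vanishes by Lemma
\ref{det}(ii). The $(2,2)$ component need only be checked at the triples
$(X_0,Y_0,\lambda)$ of distinct labels. For $\lambda=Z_l$ it is
$-\eta+d\theta_l=0$, and for the other $\lambda$ the intersection is the zero
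space. Thus $Dq\in K^{3,1}$. Since $D^2=0$ each component $c$ of $Dq$ satisfies
$dc=0$. For a 1-cochain this says that $\delta c=0$, and so
$D\delta q=\delta Dq=0$.

Now define
\[
\beta=[g_1-g_1',\,g_2,\,h_2']-[g_1-g_1',\,g_2',\,h_2],
\]
where primes refer to the second copy of $W$. This is a mixed cocycle. It
vanishes on $X_1,X_2,Y_1,Y_2$ and on each $Z_l$. On $Y_0$ we have $g_2=h_2$ and
$g_2'=h_2'$, so it is a coboundary there by Lemma \ref{det}(i). On $X_0$ we may
drop the row indices, and the same lemma allows us to compute cohomology classes
as if $[f,g,h]$ were a commutative product. Since
\[
(g+g')^2(h+h')-g^2h-g'^2h'=(g-g')(gh'-g'h)
\]
in characteristic 3, the restriction of $\beta$ to $X_0$ is cohomologous to
$\delta q_{X_0}$. As $M^*$ is a direct summand, all these coboundaries may be
taken in $M^*$.

Thus $\delta q-\beta$ is a $D$-cocycle whose $(0,3)$ component is $d$-exact.
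Subtract a $D$-coboundary to remove this component. The $(1,2)$ component of the
remainder is $d$-closed, so by Lemma \ref{mixed} it can be removed in the same
way, and then so can the $(2,1)$ component. Finally $L^{3,0}=0$.
\end{proof}

\section{A Finitely Dependent Solution}

An instance of our problem is a graph $G$ of degree at most 30 in which each
node $p$ has a colour in $(\Z/3)^4$ and a label $\lambda(p)\in\Lambda$. No
relation between these is assumed.

A \emph{$j$-simplex} is an ordered $(j+1)$-tuple of pairwise adjacent nodes. A
\emph{cell} is a 4-simplex whose successive colour differences are the unit
vectors $e_{\pi1},\dots,e_{\pi4}$, for some permutation $\pi$. Let $\mu$ be the
4-chain over $\F$ in which each cell has coefficient $\sgn(\pi)$. The
3-simplices with nonzero coefficient in $\partial\mu$ are the \emph{boundary
simplices}. For a boundary simplex $\sigma$ and a node $p$ put
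\[
W_\sigma=\bigcap_{p'\in\sigma}\lambda(p'),\qquad
W_p=\bigcap_{\sigma\ni p}W_\sigma,
\]
with $W_p=W$ if $p$ lies in no boundary simplex.

Let $\cc$ be the space of antisymmetric $W$-valued functions on the oriented
edges of $G$. Let $\cz$ be the subspace of those $a$ for which
\medskip

(C1) $a(p,p')+a(p',p'')=a(p,p'')$ for any three nodes of a cell,

(C2) $a$ takes values in $W_\sigma$ on the edges of each boundary simplex
$\sigma$.
\medskip

\noindent
For a function $\psi$ on the nodes write $d\psi(p,p')=\psi(p')-\psi(p)$. The
\emph{elementary} cocycles are the functions $d\psi$ for which $\psi$ is
supported at one node $p$ and $\psi(p)\in W_p$. They belong to $\cz$.

Let $a\in\cz$ and let $c\in K$ have total dimension $k$. On the $k$-dimensional
faces of boundary simplices define
\begin{equation}\label{pull}
(a^*c)(p_0,\dots,p_k)=\sum_{i=0}^k
c_{\lambda(p_0)\dots\lambda(p_i)}
\bigl(a(p_i,p_{i+1}),\dots,a(p_{k-1},p_k)\bigr).
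\end{equation}
By (C2) the arguments lie in the required subspaces. For $k\le2$ we have
\begin{equation}\label{chain}
d(a^*c)=a^*(Dc),
\end{equation}
where $d$ on the left is the simplicial coboundary. To see this extend the
components of $c$ to polynomials on powers of $W$, which affects neither side.
Then $c$ is a sum of products of a function of the labels with a cochain on $W$.
For such a product \eqref{pull} is the cup product of the two pullbacks, and in
view of (C1) equation \eqref{chain} is the Leibniz rule. The same applies to
$c\in L$ and a pair $(a,a')$ of elements of $\cz$.

Define
\[
Q(a)=\angb{a^*q,\partial\mu},\qquad a\in\cz.
\]
For a set $S$ of nodes let $\cc_S$ consist of the functions in $\cc$ supported
on edges with an end in $S$.

\begin{lma}\label{linear}
(i) The function $Q:\cz\to\F$ is linear.

(ii) The space $\cz\cap\cc_S$ and the restriction of $Q$ to it are determined by
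the labelled subgraph induced on $S$ and its neighbours.
\end{lma}

\begin{proof}
(i) By Proposition \ref{polar} and \eqref{chain},
\begin{align*}
Q(a+a')-Q(a)-Q(a')&=\angb{(a,a')^*\delta q,\partial\mu}\\
&=\angb{(a,a')^*\beta,\partial\mu}+\angb{d(a,a')^*\gamma,\partial\mu}.
\end{align*}
The last term vanishes since $\partial\mu$ is a cycle. The cochain $\beta$ is
defined on the whole of $W\oplus W$, so its pullback is defined on all
3-simplices. By (C1) the coboundary of this pullback on a cell is a value of
$d\beta$, which is zero. So the other term vanishes too. Thus $Q$ is additive,
and $\F$ is a prime field.

(ii) A simplex on which $a$ vanishes imposes no condition and contributes
nothing to $Q(a)$. If $a\in\cc_S$ then every other simplex contains a node of
$S$. Such a simplex, and each cell of which it is a face, consists of that node
and some of its neighbours.
\end{proof}

\begin{defn}
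The problem $\Pi$ asks for a linear functional $b$ on $\cc$ such that
$b(a)=Q(a)$ for every elementary cocycle $a$.
\end{defn}

Here $b$ is presented as an antisymmetric $W^*$-valued function on the oriented
edges, each node announcing the values on its own edges, and the two ends of an
edge are required to agree. By Lemma \ref{linear}(ii), with $S$ a single node,
$\Pi$ is an LCL.

\begin{thm}\label{findep}
The problem $\Pi$ is solved on every instance by a 1-dependent outcome for which
the distribution on each set $S$ is determined by the labelled subgraph induced
on $S$ and its neighbours.
\end{thm}

\begin{proof}
Choose $b$ uniformly from the linear extensions of $Q$ to $\cc$. These exist by
Lemma \ref{linear}(i) and they are valid outputs. The output on $S$ is the
restriction of $b$ to $\cc_S$. Any functional on $\cc_S$ which agrees with $Q$
on $\cz\cap\cc_S$ has a common linear extension with $Q$. Since restriction is
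affine, the output on $S$ is uniformly distributed on the set of these
functionals, and Lemma \ref{linear}(ii) applies.

If $S$ and $S'$ are at distance at least 2 then no simplex meets both. Therefore
$\cc_{S\cup S'}=\cc_S\oplus\cc_{S'}$ and
\[
\cz\cap\cc_{S\cup S'}=(\cz\cap\cc_S)\oplus(\cz\cap\cc_{S'}).
\]
So the output on $S\cup S'$ is uniform on a product set.
\end{proof}

\section{Quantum Algorithms}

In the \emph{ternary magic square game} Alice receives $x\in\{0,1,2\}$ and
answers with $\alpha_0,\alpha_1,\alpha_2\in\F$ of sum zero. Bob receives
$y\in\{0,1,2\}$ and answers with $\alpha'_0,\alpha'_1,\alpha'_2\in\F$ of sum
zero. They win if $\alpha_y+\alpha'_x=f_{xy}$, where $f_{00}=1$ and the other
$f_{xy}$ are zero.

\begin{lma}\label{magic}
Every quantum strategy loses with probability at least $1/324$ on some pair of
questions.
\end{lma}

\begin{proof}
We may suppose that the state is a unit vector $\Psi$ and that the measurements
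are projective. Let $\omega=e^{2\pi i/3}$. Let $A_{xy}$ be the unitary
observable $\omega^{\alpha_y}$ for question $x$ and let $B_{xy}$ be
$\omega^{\alpha'_x}$ for question $y$. The three operators in a row of
$(A_{xy})$ commute and have product 1, and the same holds for each column of
$(B_{xy})$. Consider the following sequence of indices $xy$, in which each index
occurs twice:
\[
02\ 01\ 21\ 22\ 20\ 00\qquad 10\ 12\ 02\ 00\ 01\ 11\qquad 21\ 20\ 10\ 11\ 12\ 22.
\]
In each group of six the third, fourth and fifth terms form a row, and so do the
remaining three. So the product of the $A_{xy}$ in this order is 1. The product
of the $B_{xy}$ is also 1, as one sees by deleting in turn the consecutive
triples
\begin{gather*}
(20,00,10),\quad(22,12,02),\quad(01,11,21),\\
(00,20,10),\quad(01,21,11),\quad(02,12,22).
\end{gather*}
Thus the eighteen unitaries $U_{xy}=\omega^{-f_{xy}}A_{xy}\otimes B_{xy}$ have
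product $\omega^{-2}$. If $\rho$ is the largest losing probability then
$\|U_{xy}\Psi-\Psi\|^2\le3\rho$, and so
$\sqrt3=|\omega^{-2}-1|\le18\sqrt{3\rho}$.
\end{proof}

We now describe the hard instances. Fix $T$ and put $R=T+3$. The nodes are the
integer points $p=(p^1,\dots,p^4)$ of $[-R,R]^4$, two being adjacent if their
difference, in one order or the other, is a nonzero vector in $\{0,1\}^4$. The
colour of $p$ is its residue modulo 3. The cells are then the simplices of the
standard triangulation of the box, and $\mu$ is its fundamental chain. The
boundary simplices are the 3-simplices which lie in a facet and are given by
three positive unit steps in distinct directions. On the \emph{bottom} facet
$p^4=-R$ a simplex with steps $e_1,e_2,e_3$ has coefficient 1 in $\partial\mu$.
The opposite facet is the \emph{top}. The graph, colours and identifiers will be
the same in all instances, and we read the output on an edge from its
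coordinatewise lesser end.

Partition the nodes into the sets $\Omega_l$, and cover the other six facets by
the sets $B_l$, where
\begin{align*}
\Omega_0&=\{p^1\le0\},&B_0&=\{p^1=R\},\\
\Omega_1&=\{p^1>0,\ p^2\le0\},&B_1&=\{p^2=R\},\\
\Omega_2&=\{p^1,p^2>0,\ p^3\le0\},&B_2&=\{p^3=R\},\\
\Omega_3&=\{p^1,p^2,p^3>0\},&B_3&=\{\min(p^1,p^2,p^3)=-R\}.
\end{align*}
The distance from $\Omega_l$ to $B_l$ is at least $R$. Let $\phi$ be the
function with value $o_l$ on $\Omega_l$, and put
\[
a_{xy}=r_x\otimes r_y\otimes d\phi.
\]
In the instance $I(x,y)$ the bottom nodes have label $X_x$, the top nodes have
label $Y_y$, and every other boundary node has label $Z_l$ for the least $l$
such that it lies in $B_l$. The interior labels play no role and we fix them
once and for all.

\begin{lma}\label{forced}
In the instance $I(x,y)$ we have $a_{xy}\in\cz$ and $Q(a_{xy})=f_{xy}$. Suppose
that a $T$-round algorithm, with or without prior entanglement, solves $\Pi$
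with probability at least $1-\epsilon$ for every labelling of the box. Then on
$I(x,y)$ its output satisfies $b(a_{xy})=f_{xy}$ with probability at least
$1-5\epsilon$.
\end{lma}

\begin{proof}
For $0\le j\le4$ obtain $I_j$ from $I(x,y)$ by giving the label $X_x$ to all
boundary nodes in the sets $\Omega_l$ with $l<j$. Thus $I_0=I(x,y)$. Say that a
function $\chi$ from the nodes to $\{o_0,\dots,o_3\}$ is \emph{admissible} if,
for each $l$, it omits the value $o_l$ within distance 1 of $B_l$. The function
$\phi$ is admissible. Write $a_\chi=r_x\otimes r_y\otimes d\chi$.

The space $r_x\otimes r_y\otimes V$ lies in $X_x\cap Y_y$. If a boundary simplex
of $I_j$ has a node labelled $Z_l$ then all admissible functions omit $o_l$ on
that simplex, so that the differences of their values lie in $V_l$. It follows
that $a_\chi\in\cz$ in each $I_j$. It also follows that
$r_x\otimes r_y\otimes(\chi(p)-\chi'(p))\in W_p$ for admissible $\chi,\chi'$ and
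every $p$, so that $a_\chi-a_{\chi'}$ is a sum of elementary cocycles. In $I_4$
every $W_p$ contains $X_x$, and so $a_\chi$ itself is such a sum.

Next we compute $Q(a_{xy})$ in $I_0$. No boundary simplex carries both $X_0$ and
$Y_0$, so by \eqref{q} only those whose first node has label $X_0$ contribute.
There are none unless $x=0$. In that case the contributions vanish for $y=1,2$,
while for $y=0$ the simplex $(p_0,\dots,p_3)$ contributes its coefficient times
\[
\det\bigl(d\phi(p_0,p_1),\,d\phi(p_1,p_2),\,d\phi(p_2,p_3)\bigr).
\]
This is zero unless $\phi$ takes all four values. As the coordinates do not
decrease along the simplex, this requires $p_l\in\Omega_l$ for each $l$. Then
the steps are $e_1,e_2,e_3$ and $p_0=(0,0,0,-R)$. This one simplex contributes
1, and so $Q(a_{xy})=f_{xy}$.

Let $\rho_j(\chi)$ be the probability that $b(a_\chi)\ne Q(a_\chi)$ on $I_j$,
where $Q$ is the functional of that instance. For a valid output the linear
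functional $b-Q$ on $\cz$ annihilates the elementary cocycles. Therefore
\[
\rho_j(\chi)\le\rho_j(\chi')+\epsilon,\qquad \rho_4(\chi)\le\epsilon
\]
for admissible $\chi,\chi'$. Let $\phi_l$ agree with $\phi$ within distance 1 of
$B_l$ and be equal to $o_l$ elsewhere. This function is admissible, and
$a_{\phi_l}$ is supported on edges with an end within distance 1 of $B_l$. The
instances $I_l$ and $I_{l+1}$ differ only in $\Omega_l$, whose distance from
both ends of these edges is at least $R-2>T$. So $b(a_{\phi_l})$ has the same
distribution in the two instances, and by Lemma \ref{linear}(ii) the value
$Q(a_{\phi_l})$ is the same. Thus $\rho_l(\phi_l)=\rho_{l+1}(\phi_l)$, and
\[
\rho_0(\phi)\le\rho_1(\phi_0)+\epsilon\le\rho_2(\phi_1)+2\epsilon
\le\rho_3(\phi_2)+3\epsilon\le\rho_4(\phi_3)+4\epsilon\le5\epsilon.\qedhere
\]
\end{proof}

\begin{thm}\label{main}
The LCL $\Pi$ has a 1-dependent solution of constant bounded-dependence
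locality. If $(2T+7)^4\le n$ then every $T$-round quantum-LOCAL algorithm for
$\Pi$, even with prior entanglement, fails with probability at least $1/1620$ on
some instance with $n$ nodes.
\end{thm}

\begin{proof}
The first assertion is Theorem \ref{findep}. For the second, add isolated nodes
to the box to bring its size to $n$, and let $\epsilon$ be the largest failure
probability of the algorithm.

Run the algorithm on $I(x,y)$. Assign the operation of node $p$ in layer $t$ to
Alice if $p$ is within distance $t$ of the bottom, and to Bob if $p$ is within
distance $t$ of the top. The unassigned operations do not depend on $x$ or $y$,
and they receive registers only from unassigned operations. So the unitary ones
among them may be performed first, producing a state which is independent of
$(x,y)$. Give Alice the registers which are then at nodes with $p^4\le0$ and
give Bob the rest. Since $R=T+3$, Alice can complete the computation at her
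nodes knowing only $x$, and Bob can complete it at his knowing only $y$.

In this way they obtain functionals $b_A$ and $b_B$, each supported on the edges
read from that player's nodes, and $b_A+b_B$ is distributed as $b$. Let them
answer with
\[
\alpha_j=b_A(a_{xj}),\qquad \alpha'_i=b_B(a_{iy}).
\]
Both triples have sum zero because $r_0+r_1+r_2=0$, and
$\alpha_y+\alpha'_x=b(a_{xy})$. By Lemma \ref{forced} this strategy loses with
probability at most $5\epsilon$ on each pair of questions, and Lemma \ref{magic}
gives $5\epsilon\ge1/324$.
\end{proof}

\noindent{\bf Remarks.} 1. There is an LCL which takes $O(\log n)$ rounds with
shared randomness and has bounded-dependence locality $\Omega(\sqrt n)$
\cite{bal-sh}. With Theorem \ref{main} this shows that the bounded-dependence
model and quantum-LOCAL with prior entanglement are incomparable for LCLs.

2. Every LCL of classical complexity $O(\log^*n)$ has a finitely dependent
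solution \cite{akb} and a constant round quantum algorithm \cite{fls}. The
problem $\Pi$ shows that the first of these conclusions does not imply the
second.

\section{The Size of the Gap}

If the dependence range is allowed to grow slowly then four dimensions can be
replaced by two. The problem will be to find a connection on a square grid with
curvature 1 modulo 3 in every square. This is impossible on a torus of side
$2^m$. We attach binary counters to the grid so that such a torus cannot fit in
a graph with $n$ nodes unless the counters are short, and we excuse the nodes
which find a short or faulty counter. Excuses are certified by chains of
pointers, a familiar device for LCLs (see \cite{bal-new}). The lower bound runs
an algorithm on a graph which is larger than it has been told, as in \cite{ckp}.

Fix $k\ge1$. For $m\ge1$ and $i\in\Z/m^k$ let $c_m(i)$ be the word of length $m$
over $\{0,1\}^k$ whose $r$th track has a single 1, in the position given by the
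$r$th digit of $i$ in base $m$. Fix a deterministic finite automaton which reads
two words of equal length in parallel, accepts precisely the pairs
$(c_m(i),c_m(i+1))$, and records in its final state whether $i=0$. Such an
automaton need only note, for each track, whether each word has a single 1,
whether it is first or last, and whether it stays put or advances by one place.

An instance of $\Pi_k$ has degree at most 6. Some half-edges are marked $E$, $N$
or $U$. If $p$ has exactly one half-edge marked $E$ then $Ep$ denotes the node
to which it leads, and similarly for $Np$ and $Up$. Each node has two flags,
\emph{base} and \emph{top}, digits $\xi,\zeta$ and carries $\xi',\zeta'$ in
$\Z/2$, a letter in $\{0,1\}^k$, a state $s$ of the automaton, and a \emph{key}
$\kappa\in\{0,1\}$. Let $s^+(p)$ be the state reached from $s(p)$ on reading the
letters of $p$ and $Ep$.

\begin{defn}
A node $p$ is \emph{sound} if all the nodes named in the applicable conditions
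below exist, and

(i) $Ep$ and $Np$ have the same flags as $p$, and
\begin{gather*}
\xi(Ep)=\xi(p)+\xi'(p),\qquad \xi(Np)=\xi(p),\\
\zeta(Np)=\zeta(p)+\zeta'(p),\qquad \zeta(Ep)=\zeta(p),
\end{gather*}

(ii) if $p$ is a base node then $ENp=NEp$, both carries are 1 and $s(p)$ is the
initial state,

(iii) if $p$ is not a top node then $EUp=UEp$, $NUp=UNp$, $s(Up)=s^+(p)$,
$\xi'(Up)=\xi(p)\xi'(p)$ and $\zeta'(Up)=\zeta(p)\zeta'(p)$,

(iv) if $p$ is a top node then $s^+(p)$ is accepting.

\noindent
A \emph{tick} is a step from $p$ to $Ep$, where $p$ is a sound top node for
which $s^+(p)$ records $i=0$.
\end{defn}

The output at $p$ consists of $b_E(p),b_N(p)\in\F$ and subsets $J_1(p),J_2(p)$
of $\{0,1\}$. Put $J_0(p)=\{\kappa(p)\}$. There are two rules, and both are
locally checkable.
\medskip

(R1) For $j=1,2$, if $p$ is unsound then $J_j(p)\subseteq\{\kappa(p)\}$. If $p$
is sound then $J_j(p)$ is contained in the union of $J_j(Ep)$, $J_j(Np)$, the
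set $J_j(Up)$ if $Up$ exists, and the set $J_{j-1}(Ep)$ if the step to $Ep$ is a
tick.

(R2) If $p$ is a sound base node and $J_2(p)$ is empty then
\begin{equation}\label{flux}
b_E(p)+b_N(Ep)-b_E(Np)-b_N(p)=1.
\end{equation}

\begin{lma}\label{upper}
The problem $\Pi_k$ has bounded-dependence locality $O(\log^kn)$.
\end{lma}

\begin{proof}
Let $h$ be least with $2^h>n$ and put $t=2h^k+h+3$. Starting from empty sets,
replace every $J_j(p)$ by its upper bound in (R1), and do this $t$ times. The
sets increase, so the result satisfies (R1). It is determined within radius
$t+O(1)$. Call $p$ \emph{bound} if (R2) now applies to it. A walk of fewer than
$t$ steps $E,N,U$ from a bound node meets only sound nodes and contains at most
one tick.

Let $p$ be bound, and suppose that $U^{m-1}p$ is the first top node above $p$,
with $m\le h$. By soundness the columns above $p,Ep,\dots,E^{2m^k}p$ all have
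height $m$ and carry consecutive words $c_m(i),c_m(i+1),\dots$. The walk up the
first column and along the tops then contains two ticks, which is impossible. So
the column above $p$ has at least $h$ nodes before any top node, and the same is
true for $Ep$, $Np$ and $ENp$. At each of these four nodes the first $h$ digits
$\xi$ of the column define a residue $x\in\Z/2^h$. By (i), (ii) and (iii) it
increases by 1 along the two $E$-steps of the square at $p$ and is constant
along the two $N$-steps.

Let $\Gamma$ be the set of steps belonging to the squares at bound nodes. Since
$2^h>n$ some residue is not a value of $x$. Cutting $\Z/2^h$ there we lift $x$
to an integer function $\tilde x$ which increases by 1 along the $E$-steps of
$\Gamma$ and is constant along its $N$-steps. The digits $\zeta$ give a function
$\tilde y$ with the roles reversed. Choose independent uniform values
$\psi(p)\in\F$ and put
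\[
b_E(p)=\psi(Ep)-\psi(p),\qquad b_N(p)=\psi(Np)-\psi(p)+\tilde x(p)
\]
when the step in question is in $\Gamma$, all other values being zero. Then
\eqref{flux} holds at every bound node.

The steps of $\Gamma$ which start in a set $S$ are determined within distance
$t+O(1)$ of $S$. On each connected component of this set of steps they determine
$\tilde x$ up to a constant $c$. Adding $c$ to $\tilde x$ on a component has the
same effect as adding $c\tilde y$ to $\psi$ there, and so it does not alter the
distribution. This gives condition (i) of Definition \ref{bd}. Condition (ii)
holds since, in a given instance, the output at $p$ depends only on the values
of $\psi$ at $p$ and its neighbours.
\end{proof}

We use the local lemma of Erd\H os and Lov\'asz \cite{el} in the following form.
If each of finitely many events has probability at most $\rho$ and is
independent of the family of all but at most $d$ of the others, where $d\ge1$
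and $4\rho d\le1$, then with positive probability none of them occurs.

\begin{thm}\label{second}
The LCL $\Pi_k$ has bounded-dependence locality $O(\log^kn)$. A quantum-LOCAL
algorithm without prior entanglement which solves it with failure probability at
most $1/400$ needs $\Omega(n^{k/(2k+1)})$ rounds.
\end{thm}

\begin{proof}
In view of Lemma \ref{upper} only the lower bound remains. Let $m$ be the
largest power of 2 with $m^{2k+1}\le n$, and put $H=m^k$. We take $n$ large, so
that $8$ divides $H$ and $2H$ divides $2^m$. Suppose that the algorithm for $n$
nodes uses $T<H/8$ rounds.

Consider the grid on $(\Z/2^m)^2\times\{0,\dots,m-1\}$, with $E,N,U$ the three
unit steps, base nodes in the first layer and top nodes in the last. The column
at $(x,y)$ carries the binary digits of $x$ and $y$, the word $c_m(x\bmod H)$,
and the corresponding carries and states. All keys are 0. Every node is sound
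and the ticks are at the multiples of $H$. Choose identifiers in
$\{1,\dots,H^2m\}$, and port numbers, with period $H$ in both horizontal
directions, the identifiers being distinct within a period. Run the algorithm
for $n$ nodes on this larger graph.

Divide the base into square blocks of side $H/8$. For a block $B$ let $F_B$ be
the event that \eqref{flux} fails at some node of $B$. Cut out the $H\times H$
window of columns which extends $3H/8$ beyond $B$ to the west and south, and add
isolated nodes to obtain an instance of size $n$. The unsound nodes of the
window are those on its east and north sides. Form two instances by giving these
nodes the common key 0 or the common key 1. In both of them the outputs on $B$
and its neighbours have the same distribution as on the torus.

Walks in the window have bounded length and contain at most one tick. By (R1), a
valid output therefore has $J_2(p)\subseteq\{0\}$ throughout the window in the
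first instance and $J_2(p)\subseteq\{1\}$ throughout it in the second. It
follows that on the torus, with probability at least $1-2/400$, the sets
$J_2(p)$ are empty on $B$ and (R2) holds on $B$. So $F_B$ has probability at
most $1/200$.

Outputs at distance greater than $2T$ are independent, so $F_B$ is independent
of the events of the blocks outside the $7\times7$ array centred at $B$. As
$4\cdot48<200$, there is an output satisfying \eqref{flux} at all $4^m$ base
nodes. The left hand sides sum to zero, and so $4^m=0$ in $\F$, which is false.
Thus $T\ge m^k/8$.
\end{proof}

Together with the simulation in \cite{bal-adv}, Theorem \ref{second} shows that
$1/2$ is the supremum of the exponents $c$ for which an LCL of polylogarithmic
bounded-dependence locality can require $\Omega(n^c)$ quantum rounds. For
constant locality, and for algorithms with prior entanglement, Theorem
\ref{main} places the corresponding supremum between $1/4$ and $1/2$. We have
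not determined it in these cases.

\end{document}
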